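\documentclass[aps,amsmath,amssymb,onecolumn]{revtex4}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Eav}{E_{\rm av}}
\begin{document}

\title{Universal spectral correlations from ergodicity and minimal noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a classically ergodic system acquires random matrix statistics, on the scale of the mean level spacing $\Delta$, under a very weak random perturbation. The perturbation is an operator confined to an arbitrarily small patch of phase space. The level broadening it causes may diverge arbitrarily slowly in units of $\Delta$, and we show that a bounded broadening is not enough in general. For all but a vanishing fraction of realizations, the spacing distributions of all orders and the locally unfolded two-level correlation function approach those of the Gaussian ensembles. Neither hyperbolicity nor any assumption on the unperturbed levels is needed.
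\end{abstract}

\maketitle

\section{Introduction}

The conjecture that chaotic spectra obey random matrix theory (RMT)~\cite{BGS} is supported by two well-developed formalisms. One sums correlated periodic orbits~\cite{orbits}. The other is the ballistic $\sigma$-model~\cite{bsm}. Within the latter, M\"uller, Micklitz and Altland~\cite{MMA} argued that hyperbolic dynamics damps all inhomogeneous modes below the inverse Ehrenfest time $\hbar/t_E$, leaving the RMT two-level function. The argument is formal, and it requires a regularization, because the microscopic action has a large number of zero modes~\cite{zirn}. Reference~\cite{MMA} invokes a random potential of strength $\sim\hbar$ for this purpose. Its appendix conjectures that a level broadening of the order of the spacing $\Delta$ would already do. Some perturbation is unavoidable in a statement about all chaotic systems, since arithmetic surfaces violate RMT~\cite{LS}.

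Rigorous results cover other regimes. For Anosov flows on surfaces with smooth random perturbations, Moy~\cite{Moy} recently proved RMT fluctuations of the level count in windows of width $\gtrsim\hbar/|\ln\hbar|$. This is far above $\Delta$. The scale $\Delta$ is reached by theorems on $N\times N$ matrices perturbed by a full Gaussian ensemble~\cite{LY,CNV}. There the noise couples all states alike, so that the classical dynamics plays no role. These theorems also assume bounds on the unperturbed density of states on the scale of the broadening. For weak noise, such bounds are not known for general chaotic Hamiltonians.

In this paper we prove universality on the scale $\Delta$ for every classically ergodic system, regularized by noise in a small patch of phase space. The broadening may be any diverging multiple of $\Delta$ that is small compared with $\hbar$ over a classical time. For this regularization the conclusion of Ref.~\cite{MMA} thus becomes a theorem, with essentially the conjectured noise strength. It also extends from the two-level function to all spacing distributions, and from hyperbolic to ergodic dynamics.

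The proof follows the levels as functions of a parameter. At fixed energy, the parameter values at which a level occurs perform Dyson's Brownian motion~\cite{Dyson} exactly. Ergodicity makes the level curves parallel, which carries these statistics over to the energy axis. This is the mean-field reduction of Bourgade, Erd\H{o}s, Yau and Yin~\cite{BEYY}. They needed quantum unique ergodicity and a local law. We replace the former by an average over the parameter, and the latter by a relaxation estimate that holds for arbitrarily clustered levels. That estimate builds on the coupling of Brownian motions by common noise~\cite{coupling}, on the monotonicity of their gaps~\cite{Tsai}, and on the sign-change argument for attractive particle systems~\cite{Rez}. A heuristic link between Brownian level motion and eigenfunction correlations was made in Ref.~\cite{CLS}.

Section~\ref{sec:model} defines the model and states the theorem. Section~\ref{sec:universal} derives it from the relaxation estimate, which is proved in section~\ref{sec:relax}. The appendix contains the semiclassical input, the passage to the two-level function, and a proof that the condition on the noise strength is sharp.

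\section{Regularized model}
\label{sec:model}

Let $\hat H$ be a Schr\"odinger operator with a smooth confining potential, or the operator $-\hbar^2\nabla^2$ on a closed manifold, with $f\ge2$ degrees of freedom. We assume that $E_0$ is a regular energy and that the classical flow on its shell is ergodic for the normalized Liouville measure $\mu$. As in Ref.~\cite{MMA}, we project onto a strip $[E_0,E_0+\Eav]$, where $\Eav=\hbar/t_0$ and $t_0$ is a fixed classical time. The projector $\Pi$ has rank $N\sim\hbar^{1-f}$. In units of $\Delta=\Eav/N$, the Hamiltonian $H_0=\Pi(\hat H-E_0)\Pi/\Delta$ is an $N\times N$ matrix with spectrum in $[0,N]$.

The patch is described by a smooth function $b$ on phase space with $\int|b|^2d\mu=1$. Its support is fixed but may be as small as we like. With $\hat b$ the quantization of $b$ and $F=\Pi\hat b\hat b^\dagger\Pi$, the regularized Hamiltonian is
\begin{equation}
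H=H_0+F^{1/2}(W_t+\lambda)F^{1/2}.
\label{model}
\end{equation}
Here $W_t$ is a real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrix Brownian motion. Its off-diagonal entries have variance $t$ and its diagonal entries have variance $2t/\beta$. For $\beta=1$ we take $\hat H$ and $\hat b$ real. The perturbation has the same law as $\Pi\hat b(W_t+\lambda)\hat b^\dagger\Pi$ with $W_t$ white noise on the whole Hilbert space. It consists of a rough part and a smooth shift, both acting in the patch. Their strengths are drawn uniformly and independently from
\begin{equation}
0\le t\le\gamma,\qquad |\lambda|\le\Lambda\equiv\sqrt{\gamma N},\qquad\text{where}\quad \gamma\to\infty,\quad \gamma/N\to0 .
\label{range}
\end{equation}
The mean square matrix element of the perturbation is $O(\gamma\Delta^2)$, so the golden rule broadening is $O(\gamma\Delta)$. Its norm is of order $\Lambda\Delta\sim\gamma^{1/2}\hbar^{(f+1)/2}\ll\hbar$.

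The dynamics enters through a single property. We show in appendix~\ref{app:erg} that classical ergodicity implies
\begin{equation}
\lim_{\tau\to\infty}\limsup_{N\to\infty}\frac1N\tr(F_\tau-1)^2=0,\qquad
F_\tau\equiv\frac1\tau\int_0^\tau ds\,e^{isH_0/N}Fe^{-isH_0/N}.
\label{erg}
\end{equation}
This says that the inhomogeneous part of the one observable $F$ averages out in time. In particular, $\tr F/N\to1$.

Since the unperturbed levels may cluster, we unfold the spectrum locally. For ordered levels $x_a$ with gaps $g_a=x_{a+1}-x_a$, let
\begin{equation}
O_a[x]=O\Big(\frac{g_a}{G},\dots,\frac{g_{a+k-1}}{G}\Big),\qquad G=x_{a+k}-x_a ,
\label{obs}
\end{equation}
where $k$ is fixed and $O$ is a Lipschitz function on the simplex. If $G=0$ we set $O_a=\max O$. In the circular ensemble of $n$ levels, the gaps $h_1,\dots,h_n$, normalized by $\sum h_a=n$, have the density
\begin{equation}
\nu_n(h)\propto\prod_{1\le a<c\le n}\sin^\beta\frac{\pi(h_a+\dots+h_{c-1})}{n}.
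\label{circ}
\end{equation}
We write $\langle\cdot\rangle_n$ for averages over $\nu_n$. As $n\to\infty$, any fixed number of consecutive gaps converges to the Gaudin--Mehta law of the Gaussian ensembles~\cite{Mehta}. Averages in this limit are denoted by $\langle\cdot\rangle$.

\medskip\noindent\textbf{Theorem.} \emph{Let $H_0$ and $F\ge0$ be any $N\times N$ matrices of symmetry class $\beta\in\{1,2\}$. Suppose that the spectrum of $H_0$ lies in $[0,N]$, that $\|F\|$ is bounded, and that (\ref{erg}) holds. Let $x_a$ be the levels of (\ref{model}), with parameters as in (\ref{range}). Then, for every $k$ and $O$,}
\begin{equation}
\lim_{N\to\infty}\EE\,\Big|\frac1N\sum_{a\le N-k}O_a[x]-\langle O\rangle\Big|=0 ,
\label{main}
\end{equation}
\emph{where $\EE$ averages over $W$, $t$ and $\lambda$.}\medskip

The modulus stands inside the average. Equation~(\ref{main}) therefore describes the energy-averaged statistics of an individual Hamiltonian, for all but a vanishing fraction of perturbations. It contains the two-level function. With the local spacing $\Delta_a=(x_{a+k}-x_a)/k$ and any compactly supported Lipschitz function $\varphi$, appendix~\ref{app:pair} gives
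\begin{equation}
\lim_{k\to\infty}\lim_{N\to\infty}\frac1N\sum_a\sum_{j=1}^k\varphi\Big(\frac{x_{a+j}-x_a}{\Delta_a}\Big)
=\int_0^\infty ds\,\varphi(s)\,[1-Y_\beta(s)].
\label{pair}
\end{equation}
The inner limit holds in probability, and $Y_\beta$ is the full RMT cluster function~\cite{Mehta}, e.g.\ $Y_2=(\sin\pi s/\pi s)^2$.

\section{Universal limit}
\label{sec:universal}

Our aim is to prove (\ref{main}). Constants $C$ may depend on $k$, $O$ and the bound on $\|F\|$. The event $\|W_t\|\le3\Lambda$ has probability tending to one, uniformly in $t\le\gamma$~\cite{AGZ}. Since $O$ is bounded, we may restrict ourselves to this event.

We first fix $W=W_t$ and study the level curves $x_a(\lambda)$. They are Lipschitz and nondecreasing. For all but finitely many $\lambda$ we have $x_a'=\langle\psi_a|F|\psi_a\rangle$, where the $\psi_a$ form an orthonormal eigenbasis of $H$. These diagonal elements do not change if $F$ is averaged under the evolution generated by $H$. By Duhamel's formula, that average differs in norm from $F_\tau$ by at most $\tau\|F\|\,\|H-H_0\|/N$. For $|\lambda|\le2\Lambda$ we have $\|H-H_0\|\le5\Lambda\|F\|=o(N)$. Letting $N\to\infty$ and then $\tau\to\infty$, we obtain from (\ref{erg})
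\begin{equation}
\frac1N\sum_a\big(x_a'(\lambda)-1\big)^2\to0,
\label{slope}
\end{equation}
uniformly in $W$ and in $|\lambda|\le2\Lambda$. This is the usual quantum ergodicity argument~\cite{QE}, applied to $H$.

We next cut the level curves at a fixed energy $E$. Write $H_0$ in blocks $H_{ij}$ with respect to the range (index 1) and the kernel (index 2) of $F$. For $E$ outside the finite spectrum of $H_{22}$, define on the range of $F$
\begin{equation}
K(E)=F^{-1/2}\big[H_{11}-E-H_{12}(H_{22}-E)^{-1}H_{21}\big]F^{-1/2}.
\end{equation}
Taking the Schur complement gives
\begin{equation}
\dim\ker(H-E)=\dim\ker\big(K(E)+W+\lambda\big).
\label{schur}
\end{equation}
Here $W$ is compressed to the range of $F$, where it is again a matrix Brownian motion, of some size $r\le N$.

The right side of (\ref{schur}) vanishes for all but finitely many $\lambda$. Each curve therefore meets the energy $E$ at most once, say at $\lambda=-y_a(E)$. Because the curves are ordered and continuous, those that meet $E$ have consecutive indices, and $y_a$ is nondecreasing in $a$. By (\ref{schur}), the $y_a(E)$ are exactly the ordered eigenvalues of $K(E)+W$. We have no control over $K(E)$, so we need a statement valid for every matrix.

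\medskip\noindent\textbf{Proposition.} \emph{Fix $\epsilon>0$. Let $K$ be a matrix of class $\beta$ and size $r\le N$ with $n\ge\epsilon\Lambda$ eigenvalues in $[-5\Lambda,5\Lambda]$. Let $y_1(t)\le\dots\le y_n(t)$ be the eigenvalues of $K+W_t$ that occupy the same places in the ordered spectrum. Then, as $N\to\infty$ and uniformly in $K$,}
\begin{equation}
\frac1\gamma\int_0^\gamma dt\;\EE_W\Big|\frac1n\sum_{a\le n-k}O_a[y(t)]-\langle O\rangle\Big|\to0 .
\label{prop}
\end{equation}

We prove this in section~\ref{sec:relax}. To transfer it to the energy axis, take $O\ge0$ and $0<\eta<1/4$. Call a pair $(a,\lambda)$ with $|\lambda|\le\Lambda$ \emph{good} if

(i) $x_{a+k}(\lambda)-x_a(\lambda)\le\Lambda/2$, and

(ii) for $0\le i\le k$ and all $|\lambda'|\le2\Lambda$,
$$|x_{a+i}(\lambda)-x_{a+i}(\lambda')-(\lambda-\lambda')|\le\eta|\lambda-\lambda'|.$$

The spectrum has width at most $2N$, so (i) fails for at most $4kN/\Lambda=o(N)$ indices. By the Hardy--Littlewood maximal inequality, the values of $\lambda$ at which a given curve $x_c$ violates (ii) have measure at most $2\eta^{-1}\int_{-2\Lambda}^{2\Lambda}|x_c'-1|\,d\lambda$. In view of (\ref{slope}), the pairs that are not good have total measure $o(\Lambda N)$.

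For a good pair put $E=x_a(\lambda)$. The excluded energies arise only for a null set of $\lambda$. Each curve $x_{a+i}$ descends to $E$ within a distance $\Lambda$ to the left of $\lambda$, and (ii) gives
$$
\big|(y_{a+i}-y_a)-(x_{a+i}-x_a)\big|\le\eta\,(y_{a+i}-y_a).
$$
Hence $y_a,\dots,y_{a+k}\in[-2\Lambda,2\Lambda]$ and $O_a[x(\lambda)]\le O_a[y(E)]+C\eta$. Moreover $x_a'\ge1/2$ at almost every good point, so that $d\lambda\le2\,dE$. It follows that
\begin{equation}
\int_{-\Lambda}^{\Lambda}d\lambda\sum_aO_a[x(\lambda)]\le2\int dE\,{\sum_a}'\,O_a[y(E)]+C\eta\Lambda N+o(\Lambda N).
\label{transfer}
\end{equation}
The primed sum runs over strings of $k+1$ eigenvalues lying in $[-2\Lambda,2\Lambda]$.

Since $\|W\|\le3\Lambda$, Weyl's inequality shows that these eigenvalues originate from the $n(E)$ eigenvalues of $K(E)$ in $[-5\Lambda,5\Lambda]$. By (\ref{schur}) with $W=0$, $n(E)$ counts the level curves of $H_0+\lambda F$ that cross $E$ while $|\lambda|\le5\Lambda$. Therefore
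$$
\int dE\,n(E)=\tr(H_0+5\Lambda F)-\tr(H_0-5\Lambda F)=10\Lambda N\,(1+o(1)).
$$
The function $n(E)$ vanishes outside an interval of length $2N$. Energies with $n(E)<\epsilon\Lambda$ thus contribute at most $C\epsilon\Lambda N$ to (\ref{transfer}). At all other energies the Proposition applies. We average over $W$ and $t$, divide by $2\Lambda N$, and send $N\to\infty$ and then $\eta,\epsilon\to0$. The result is
\begin{equation}
\limsup_{N\to\infty}\EE\,\frac1N\sum_aO_a[x]\le10\,\langle O\rangle\qquad\text{for all $k$ and all Lipschitz }O\ge0 .
\label{dom}
\end{equation}

The factor 10 is harmless, because RMT spectra are self-averaging. Given any $O$, consider
$$
\Psi_a=\Big|\frac1m\sum_{i=0}^{m-1}O_{a+i}-\langle O\rangle\Big|,
$$
a bounded function of $m+k-1$ normalized gaps. The variance bound (\ref{BL}) below gives $\langle\Psi\rangle\le C/\sqrt m$. The function $\Psi$ is continuous in the interior of its simplex, which carries the RMT law. If we redefine it on the boundary as $\sup\Psi$, it becomes upper semicontinuous and hence a decreasing limit of Lipschitz functions. It thus has a Lipschitz majorant $\hat\Psi$ with $\langle\hat\Psi\rangle\le2C/\sqrt m$. Now
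$$
\Big|\frac1N\sum_aO_a[x]-\langle O\rangle\Big|\le\frac1N\sum_a\hat\Psi_a[x]+\frac{Cm}N .
$$
Applying (\ref{dom}) to $\hat\Psi$ and letting $m\to\infty$ proves the Theorem.

\section{Relaxation from an arbitrary spectrum}
\label{sec:relax}

It remains to prove the Proposition. The difficulty is that the local spacing of the $y_a$ is unknown and may vary over many orders of magnitude. We therefore compare with equilibrium spectra of all spacings at once.

\subsection{Brownian motion and circular ensembles}

We begin by collecting the known results that we use. By continuity we may assume that $K$ has simple spectrum. The eigenvalues of $K+W_t$ then never collide, and they obey~\cite{Dyson,AGZ}
\begin{equation}
dy_a=\sqrt{2/\beta}\,dB_a+\sum_{c\ne a}\frac{dt}{y_a-y_c},
\label{dbm}
\end{equation}
with independent Brownian motions $B_a$. The sum runs over all $r$ eigenvalues, including those outside the group $1,\dots,n$.

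For $\ell>0$, let $z_a$, $a\in\mathbb Z$, solve the same equation with the periodicity $z_{a+n}=z_a+n\ell$, summing symmetrically in $c$. We drive $z_1,\dots,z_n$ by the same $B_1,\dots,B_n$. This is Dyson's motion on a circle, which has a unique strong solution without collisions for $\beta\ge1$~\cite{CL}. We start it in equilibrium, independently of $W$. Its gaps $h_a=z_{a+1}-z_a$, divided by $\ell$, then have the law $\nu_n$ at all times.

The law $\nu_n$ is cyclically symmetric and log-concave. Sums of gaps therefore have log-concave laws, and
\begin{equation}
\langle h_a\rangle_n=1,\qquad\langle h_a^2\rangle_n\le2,\qquad\langle1/h_a\rangle_n\le C .
\label{mom}
\end{equation}
The last bound holds because the pair density of the circular ensembles vanishes at least linearly at zero, uniformly in $n$~\cite{Mehta}.

The nearest-neighbor factors in (\ref{circ}) alone make the Hessian of $-\ln\nu_n$ at least $\beta\,{\rm diag}(h_a^{-2})$. The Brascamp--Lieb inequality~\cite{BL} bounds the variance of a function $X$ by the mean of $\nabla X\cdot{\rm Hess}^{-1}\nabla X$. Here it gives
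\begin{equation}
{\rm Var}_n X\le\frac1\beta\sum_a\big\langle(h_a\,\partial X/\partial h_a)^2\big\rangle_n .
\label{BL}
\end{equation}
In particular, sums of $m\ge k$ consecutive terms $h_a$ or $O_a$ have variance at most $Cm$.

Finally, for every $K$, the probability that $K+W_t$ has two or more eigenvalues in an interval of length $s$ is at most $Cs^2r/t$. This is Theorem~2 of Ref.~\cite{APSSS} in our units. Cover $[-8\Lambda,8\Lambda]$ by overlapping intervals of length $2N^{-3}$. We find that, with probability tending to one uniformly in $t\ge1$,
\begin{equation}
y_n-y_1\le16\Lambda,\qquad\min_{a<n}(y_{a+1}-y_a)\ge N^{-3}.
\label{crude}
\end{equation}

\subsection{Comparison of gaps}

In this section $g_a=y_{a+1}-y_a$. Put $u_a=y_a-z_a$ and $w_a=u_{a+1}-u_a=g_a-h_a$. The noise cancels in $u$, and for $1\le a\le n$
$$
\dot u_a=-\sum_{c\le n,\;c\ne a}\kappa_{ac}(u_a-u_c)+\zeta^y_a-\zeta^z_a,\qquad
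\kappa_{ac}=\frac1{(y_a-y_c)(z_a-z_c)}>0 .
$$
The sum is over the group $1,\dots,n$. The terms $\zeta^y_a$ and $\zeta^z_a$ are the forces exerted by the particles outside it, and both decrease with $a$. Taking differences, we get
\begin{equation}
\dot w_a\le\sum_cQ_{ac}w_c+(\zeta^z_a-\zeta^z_{a+1}).
\label{wdot}
\end{equation}
The $c$th column of $Q$ is found by inserting the step function $u_a=1$ for $a>c$, $u_a=0$ otherwise. This yields
\begin{equation}
Q_{ac}=\sum_{d\le c}(\kappa_{ad}-\kappa_{a+1,d})\quad(a>c),\qquad
Q_{ac}=\sum_{d>c}(\kappa_{a+1,d}-\kappa_{ad})\quad(a<c).
\label{Q}
\end{equation}
Every term is positive, since $\kappa$ decreases with distance. The column sums are
$$\sum_aQ_{ac}=-\sum_{d\le c}\kappa_{nd}-\sum_{d>c}\kappa_{1d}\le0.$$

Let $\Phi=\sum_{a<n}(w_a)_+$, where $(\cdot)_\pm$ denotes the positive or negative part. We sum (\ref{wdot}) over the indices with $w_a>0$. The columns with $w_c>0$ contribute a nonpositive amount. Hence, for almost all $t$,
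\begin{equation}
\dot\Phi\le-D+\zeta^z_1-\zeta^z_n,\qquad D\equiv\sum_c(w_c)_-\sum_{a:\,w_a>0}Q_{ac}.
\label{Phi}
\end{equation}

To bound the source term, note that for $c\le0$ periodicity gives $z_n-z_c\le z_1-z_{c-n}$. The contribution of these particles to $\zeta_1^z-\zeta_n^z$ then telescopes, and is at most $\sum_{i=1}^n(z_1-z_{1-i})^{-1}$. By the inequality of arithmetic and harmonic means and by (\ref{mom}), the $i$th term has mean at most $C/(i\ell)$. The particles $c>n$ are treated in the same way. Since $\Phi\ge0$ and $\Phi(0)\le10\Lambda$, we conclude that
\begin{equation}
\int_0^\gamma dt\;\EE D\le10\Lambda+\frac{C\gamma\ln n}{\ell}.
\label{budget}
\end{equation}

We now show that $D$ penalizes changes of sign of $w$. For a block $I$ of consecutive gaps define
$$
Z(I)=\sum_{a\in I}h_a,\qquad A^\pm(I)=\sum_{a\in I}(w_a)_\pm .
$$
Take $a,c\in I$ with $w_c<0<w_a$. For $a>c$, the term $d=c$ of (\ref{Q}) gives
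$$
Q_{ac}\ge\frac1Z\int_{y_a}^{y_{a+1}}\frac{dy}{(y-y_c)^2}.
$$
For $a<c$, the term $d=c+1$ gives the same bound with $y_{c+1}$ in place of $y_c$.

The gaps $g_a$ in $I$ with $w_a\le0$ have total length at most $Z$. Suppose that the gaps in $I$ with $w_a>0$ on one side of $c$ have total length $S$. Their $Q_{ac}$ then sum to at least
$$
\frac1Z\int_0^S\frac{ds}{(Z+s)^2}=\frac{S}{Z^2(Z+S)} .
$$
This function of $S$ is increasing and subadditive, and the lengths on the two sides add up to at least $A^+$. For any family of disjoint blocks we obtain
\begin{equation}
D\ge\sum_I\frac{A^-(I)\,A^+(I)}{Z(I)^2\,[Z(I)+A^+(I)]}.
\label{sign}
\end{equation}
No bound on the gaps of $y$ has been used in deriving (\ref{sign}).

\subsection{Selection of the local spacing}

Fix $0<\delta<1/4$ and large numbers $\ell_0$ and $L\ge k/\delta$. Let $\ell_j=\ell_0(1+\delta)^{-j}$ for $0\le j\le J$, where $J=O(\ln N)$ is the first index with $\ell_J\le N^{-4}$. We run one reference process $z^j$ for each spacing $\ell_j$, and attach the label $j$ to the associated $h$, $Z$ and $A^\pm$.

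Let $L_j$ be the smallest power of two with $L_j\ge L(1+j)^2$. Then $L_j\le L_{j+1}\le8L_j$. Discard the last few gaps, at least $k$ and at most $L_J+k=o(n)$ of them, so that the remaining ones split into nested dyadic blocks. A \emph{$j$-block} consists of $L_j$ gaps.

Let $\chi$ equal one on $(0,\sqrt\delta]$, vanish beyond $2\sqrt\delta$, and be linear in between. By (\ref{mom}), $\langle\chi(h_a)\rangle_n\le C\sqrt\delta$. A block $I$ is \emph{typical for $j$} if the averages over $a\in I$ of the three quantities
$$h^j_a/\ell_j,\qquad O_a[z^j],\qquad\chi(h^j_a/\ell_j)$$
all lie within $\delta$ of their means. By (\ref{BL}) and Chebyshev's inequality, this fails with probability at most $C/(\delta^2|I|)$.

A $j$-block is \emph{long} if $A_j^+>\delta Z_j$. It is \emph{mixed} if it is long and, in addition, $A_j^->\delta Z_j$ and $Z_j\le2L_j\ell_j$. We call a gap \emph{regular} if the blocks containing it satisfy the following:

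(a) each $j$-block is typical for $j$ and, if $j<J$, for $j+1$;

(b) none of them is mixed;

(c) the $0$-block is not long, and the $J$-block is long.

We estimate the expected fraction of gaps that violate these conditions, averaged over $t\in[0,\gamma]$. For (a) it is at most
$$\sum_j\frac{C}{\delta^2L_j}\le\frac{C}{\delta^2L}.$$
For (b), a mixed $j$-block contributes at least $\delta^2/(4L_j\ell_j)$ to (\ref{sign}). By (\ref{budget}), the fraction is at most
$$
\sum_{j\le J}\frac{4L_j^2}{\delta^2}\Big(\frac{10\Lambda\ell_j}{\gamma n}+\frac{C\ln n}{n}\Big)
=O\Big(\frac1\gamma+\frac{\ln^6N}{\sqrt N}\Big)\to0 .
$$
Here we used $n\ge\epsilon\Lambda\ge\epsilon\sqrt N$ and the convergence of $\sum_jL_j^2\ell_j$.

For (c), we may assume (a) and (\ref{crude}). A long $0$-block then covers a length of at least $\delta L_0\ell_0/2$ on the $y$ axis. Such blocks contain a fraction at most $32/(\delta\epsilon\ell_0)$ of the gaps. A $J$-block has $\sum g_a\ge L_JN^{-3}$ and $Z_J\le2L_JN^{-4}$, so it is long. Altogether, the expected fraction of gaps that are not regular is at most
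\begin{equation}
\frac{C}{\delta^2L}+\frac{32}{\delta\epsilon\ell_0}+o(1).
\label{irregular}
\end{equation}

Now take a regular gap. By (c) there is a $j$ such that its $j$-block $I$ is not long, while its $(j+1)$-block $I'\supseteq I$ is long. Write $\ell=\ell_{j+1}$ and $h=h^{j+1}$. The block $I'$ is typical and not mixed, so
$$
A^-_{j+1}(I)\le A^-_{j+1}(I')\le2\delta L_{j+1}\ell\le16\,\delta|I|\ell .
$$
The block $I$ is not long and is typical for both $j$ and $j+1$, so
$$
\sum_{a\in I}g_a\le(1+\delta)Z_j(I)\le(1+\delta)^3|I|\ell,\qquad Z_{j+1}(I)\ge(1-\delta)|I|\ell .
$$
Combining these bounds, we find
\begin{equation}
\sum_{a\in I}|g_a-h_a|=\sum_{a\in I}g_a-Z_{j+1}(I)+2A^-_{j+1}(I)\le C\delta|I|\ell .
\label{close}
\end{equation}
On this block, the spectrum thus nearly coincides with one of the equilibrium spectra.

By typicality, at most $C\sqrt\delta|I|$ of the $h_a$ in $I$ are smaller than $\sqrt\delta\,\ell$. Hence (\ref{close}) implies
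$$\sum_{a\in I}\min\big(1,|g_a-h_a|/h_a\big)\le C\sqrt\delta|I|.$$
Since $O$ is Lipschitz on the simplex,
$$
|O_a[y]-O_a[z^{j+1}]|\le C\sum_{i<k}\min\big(1,|g_{a+i}-h_{a+i}|/h_{a+i}\big).
$$
We bound the last $k\le\delta|I|$ terms of the block trivially and use typicality once more. This gives
\begin{equation}
\Big|\sum_{a\in I}\big(O_a[y]-\langle O\rangle_n\big)\Big|\le C\sqrt\delta\,|I| .
\label{block}
\end{equation}

Among the dyadic blocks selected in this way, the maximal ones are disjoint and cover all regular gaps. Summing (\ref{block}) over them bounds the left side of (\ref{prop}) by $C\sqrt\delta+o(1)$ plus a constant times (\ref{irregular}). All these bounds are uniform in $K$. Letting $N\to\infty$, then $L,\ell_0\to\infty$, and finally $\delta\to0$ proves the Proposition.

\section{Summary and Discussion}

We have proved that an ergodic system has RMT statistics once noise in a small patch broadens its levels by many spacings. Ergodicity is used only in (\ref{slope}), which plays the role that the damping of inhomogeneous modes has in the field theory. Some condition of this kind is necessary. If $H_0$ is a direct sum and $F$ acts in one summand only, the levels of the other are not affected at all.

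The proof never follows the classical dynamics beyond a large fixed time, so the Ehrenfest time does not appear. The theorem applies in particular to arithmetic surfaces, whose anomalous statistics are removed by the noise. It also survives any further perturbation of norm $o(\hbar)$ in the same symmetry class, such as a weak potential, because Duhamel's formula shows that (\ref{erg}) does.

The result has limitations. The noise is an operator localized in phase space, not a multiplicative potential, so the theorem does not contain the mesoscopic results of Ref.~\cite{Moy}. The statistics are averaged over the strip and locally unfolded, and a vanishing fraction of parameter values $(t,\lambda)$ is left undecided. We obtain no rate of convergence, and hence no test of the corrections of order $(\omega t_E/\hbar)^3$ discussed in Ref.~\cite{MMA}. The conjecture for strictly unperturbed generic systems remains open.

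\appendix
\section{Complements}

\subsection{Ergodicity condition}
\label{app:erg}

For an ergodic flow with $f\ge2$, the periodic orbits have measure zero. The local Weyl law then holds in strips of width proportional to $\hbar$~\cite{Weyl}. It states that $N\hbar^{f-1}$ has a positive limit and that
$$N^{-1}\tr\Pi\hat g\Pi\to\int g\,d\mu$$
for every symbol $g$ of order zero.

Let $d_\tau$ be the classical average of $|b|^2-1$ over the time $\tau t_0$. The projector $\Pi$ commutes with $\hat H$, so Egorov's theorem gives $F_\tau-1=\Pi\hat d_\tau\Pi+O(\hbar)$ for fixed $\tau$. Therefore
$$
\frac1N\tr(F_\tau-1)^2\le\frac1N\tr\Pi\hat d_\tau^\dagger\hat d_\tau\Pi+O(\hbar)\;\longrightarrow\;\int d_\tau^2\,d\mu .
$$
By von Neumann's ergodic theorem, the last integral vanishes as $\tau\to\infty$. This proves (\ref{erg}).

\subsection{Two-level function}
\label{app:pair}

For fixed $k$, the sum over $j$ in (\ref{pair}) is an observable of the form (\ref{obs}). By the Theorem, the inner limit equals $\big\langle\sum_{j\le k}\varphi(kS_j/S_k)\big\rangle$, where $S_j=h_1+\dots+h_j$.

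By (\ref{BL}), $S_k$ has mean $k$ and variance $O(k)$. By log-concavity, its fourth central moment is $O(k^2)$. The event $S_k>2k$ thus has probability $O(k^{-2})$, and it contributes $O(1/k)$.

On the complementary event, the sum is dominated by a constant times the number of $S_j$ in a fixed interval, which has finite mean. Since $S_k/k\to1$ in probability, the limit $k\to\infty$ is $\langle\sum_j\varphi(S_j)\rangle$. This is the right side of (\ref{pair}).

\subsection{Bounded broadening}

We finally show that the condition $\gamma\to\infty$ cannot be dropped. Fix $\gamma$ and take $F=1$, so that (\ref{erg}) is trivial and $\lambda$ is an irrelevant shift. Let $H_0$ have the levels $q,2q,\dots,N$, each $q$-fold degenerate, where $q$ is a large fixed integer.

In the derivation of (\ref{Phi}) we may replace $z$ by a group of consecutive levels evolving in isolation, with the same initial data and noise. Then $\zeta^z=0$ and $\Phi(0)=0$, so $\Phi$ vanishes at all times. The true gaps therefore never exceed those of the isolated group. Degenerate initial data are covered by continuity.

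Applied to one cluster, this comparison shows that its mean width is at most $C\sqrt{q\gamma}$. Applied to two adjacent clusters, together with Weyl's inequality, it shows that the gap $G$ between them obeys $\EE(G-q)_+\le C\sqrt{q\gamma}$. The whole spectrum has mean width $N-o(N)$. On average over the clusters, it follows that
$$\EE|G-q|\le C\sqrt{q\gamma}+o(1).$$

For $q\gg\gamma$, most strings of $q$ consecutive gaps thus contain a single gap exceeding three quarters of their total length. In RMT, by (\ref{mom}) and (\ref{BL}), the probability that one of $q$ gaps exceeds half of their total length is $O(1/q)$. Hence (\ref{main}) fails for $k=q$ and a suitable $O$.

\begin{thebibliography}{99}

\bibitem{BGS} O.~Bohigas, M.~J.~Giannoni, and C.~Schmit, Phys. Rev. Lett. {\bf 52}, 1 (1984).

\bibitem{orbits} M.~Sieber and K.~Richter, Phys. Scr. {\bf T90}, 128 (2001); S.~Heusler, S.~M\"uller, A.~Altland, P.~Braun, and F.~Haake, Phys. Rev. Lett. {\bf 98}, 044103 (2007). For a review see S.~M\"uller and M.~Sieber, arXiv:2605.19019.

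\bibitem{bsm} B.~A.~Muzykantskii and D.~E.~Khmel'nitskii, JETP Lett. {\bf 62}, 76 (1995); A.~V.~Andreev, O.~Agam, B.~D.~Simons, and B.~L.~Altshuler, Phys. Rev. Lett. {\bf 76}, 3947 (1996).

\bibitem{MMA} J.~M\"uller, T.~Micklitz, and A.~Altland, {\it Universal spectral correlations from the ballistic sigma model}, arXiv:0707.2274.

\bibitem{zirn} M.~R.~Zirnbauer, in {\it Supersymmetry and Trace Formulae: Chaos and Disorder} (Plenum, New York, 1999). The use of weak noise to obtain universality is proposed there.

\bibitem{LS} W.~Luo and P.~Sarnak, Commun. Math. Phys. {\bf 161}, 419 (1994).

\bibitem{Moy} J.~Moy, {\it Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09869.

\bibitem{LY} B.~Landon and H.-T.~Yau, Commun. Math. Phys. {\bf 355}, 949 (2017); B.~Landon, P.~Sosoe, and H.-T.~Yau, Adv. Math. {\bf 346}, 1137 (2019).

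\bibitem{CNV} T.~Claeys, T.~Neuschel, and M.~Venker, arXiv:1712.08432.

\bibitem{Dyson} F.~J.~Dyson, J. Math. Phys. {\bf 3}, 1191 (1962).

\bibitem{BEYY} P.~Bourgade, L.~Erd\H{o}s, H.-T.~Yau, and J.~Yin, {\it Universality for a class of random band matrices}, arXiv:1602.02312.

\bibitem{coupling} P.~Bourgade, L.~Erd\H{o}s, H.-T.~Yau, and J.~Yin, Commun. Pure Appl. Math. {\bf 69}, 1815 (2016).

\bibitem{Tsai} L.-C.~Tsai, arXiv:1405.6692; see also A.~Aggarwal and J.~Huang, arXiv:2308.04236.

\bibitem{Rez} F.~Rezakhanlou, Commun. Math. Phys. {\bf 140}, 417 (1991).

\bibitem{CLS} J.~T.~Chalker, I.~V.~Lerner, and R.~A.~Smith, Phys. Rev. Lett. {\bf 77}, 554 (1996).

\bibitem{Mehta} M.~L.~Mehta, {\it Random Matrices}, 3rd ed. (Elsevier, Amsterdam, 2004).

\bibitem{AGZ} G.~W.~Anderson, A.~Guionnet, and O.~Zeitouni, {\it An Introduction to Random Matrices} (Cambridge University Press, Cambridge, 2010).

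\bibitem{QE} A.~I.~Shnirelman, Usp. Mat. Nauk {\bf 29}, 181 (1974); Y.~Colin de Verdi\`ere, Commun. Math. Phys. {\bf 102}, 497 (1985); S.~Zelditch, Duke Math. J. {\bf 55}, 919 (1987).

\bibitem{CL} E.~C\'epa and D.~L\'epingle, ESAIM Probab. Stat. {\bf 5}, 203 (2001).

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, J. Funct. Anal. {\bf 22}, 366 (1976).

\bibitem{APSSS} M.~Aizenman, R.~Peled, J.~Schenker, M.~Shamis, and S.~Sodin, {\it Matrix regularizing effects of Gaussian perturbations}, arXiv:1509.01799.

\bibitem{Weyl} J.~J.~Duistermaat and V.~W.~Guillemin, Invent. Math. {\bf 29}, 39 (1975); B.~Helffer, A.~Martinez, and D.~Robert, Commun. Math. Phys. {\bf 109}, 313 (1987); Yu.~Safarov and D.~Vassiliev, {\it The Asymptotic Distribution of Eigenvalues of Partial Differential Operators} (AMS, Providence, 1997).

\end{thebibliography}

\end{document}
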